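\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{theorem}

\newcommand{\kk}{\mathrm{k}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

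\title[Morse matchings, degeneracy and spheres]
{Morse matchings, degeneracy and spheres in set systems of VC dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{LP-type problem, discrete Morse theory, projective dimension,
VC dimension, spherical dimension, disambiguation}

\begin{abstract}
We construct set systems of VC dimension two whose simplicial complexes have
homology in arbitrarily high degree. Using acyclic matchings on Taylor
complexes, we deduce that removing the degeneracy of a two-dimensional LP-type
problem can require arbitrarily large dimension. The same construction shows
that no function of the VC dimension bounds the spherical dimension or the
list replicability number of a finite concept class. We also prove that
half-spaces with a fixed margin have no disambiguation of bounded VC dimension.
\end{abstract}

\maketitle

\section{Introduction}

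Combinatorial notions of dimension are meant to retain the useful features of
Euclidean space after its coordinates have been discarded. They govern the
running time of algorithms in optimization and the number of samples needed in
learning. How much topology they control is far less clear.

In optimization the standard abstraction is the LP-type problem of M.~Sharir
and E.~Welzl~\cite{SW}, whose dimension is the largest size of a basis. Some
algorithms, such as that of J.~Matou\v{s}ek~\cite{M95}, require the problem to
be nondegenerate. This raises the question of Matou\v{s}ek and
P.~\v{S}kovro\v{n}~\cite{MS}: \emph{Does every LP-type problem of dimension
$d$ have a nondegenerate refinement whose dimension is bounded in terms of
$d$?} They showed that dimension $(1+\varepsilon)d$ may be needed.
Matou\v{s}ek~\cite{M09} raised the factor to $2$ by a topological argument,
and this is the best lower bound known to us. He obtained an unbounded
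increase for a weaker system of axioms, in which locality is waived at a
special value $-\infty$.

In learning theory, B.~Chornomaz, S.~Moran and T.~Waknine~\cite{CMW}
introduced the spherical dimension of a concept class, which measures the
spheres among its realizable distributions. They bounded it for classes of VC
dimension one and for extremal classes, and asked whether it is bounded in
terms of the VC dimension in general. The same question arises, for finite
classes, about the list replicability number of Z.~Chase, Moran and
A.~Yehudayoff~\cite{CMY}. Behind the first of these lies a problem of N.~Alon,
S.~Hanneke, R.~Holzman and Moran~\cite{AHHM}: can half-spaces with margin be
extended to total concepts so that the VC dimension is independent of the
ambient dimension? Such extensions are known to have unbounded
sign-rank~\cite{HHM} and unbounded Littlestone dimension~\cite{BHHLT}, but
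neither fact bounds the VC dimension from below.

Our starting point is a paper of S.~M.~Cooper, S.~El Khoury, S.~Faridi,
S.~Mayes-Tang, S.~Morey, L.~M.~\c{S}ega and S.~Spiroff~\cite{Cooper} on powers
of monomial ideals. They sort the faces of a Taylor complex into classes that
are ordered compatibly with inclusion, and pair the faces within a class by
adding or deleting one vertex. The projective dimension is then read off from
the unpaired faces. We use this argument as an obstruction. A nondegenerate
refinement supplies exactly such classes, so its dimension bounds a projective
dimension. It therefore suffices to find ideals of large projective dimension
in which every least common multiple of generators is already that of two
generators. The set systems behind these ideals turn out to answer the question
of~\cite{CMW} as well.

The following theorem collects what we prove. In it, $\vc(n,\gamma)$ is the
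least VC dimension of a disambiguation of the half-spaces with margin $\gamma$
on the sphere $\Sph^n$.

\begin{theorem}[Theorems~\ref{t:main}, \ref{t:spheres}, \ref{t:fixed} and
Corollaries~\ref{c:list}, \ref{c:caps}]\label{t:intro}\leavevmode
\begin{enumerate}
\item For every $D$ there is an LP-type problem of dimension at most two all
of whose nondegenerate refinements have dimension at least $D$.
\item For every $n$ there is a finite concept class of VC dimension at most
two with spherical dimension at least $n$ and list replicability number
greater than $n/2$.
\item For fixed $n$ we have $\vc(n,\gamma)\le2$ once $\gamma$ is close enough
to $1$. For fixed $0<\gamma<1$ we have $\vc(n,\gamma)\to\infty$ as
$n\to\infty$.
\end{enumerate}
\end{theorem}

The number two is optimal in (1) and (2), by Remark~\ref{r:one} and
\cite{CMW}. By (3), the problem of \cite{AHHM} has a negative answer for a
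fixed margin and a positive one when the margin may depend on the dimension.
As a counterpart to (1), we show that a problem of dimension $d$ with $n$
constraints always has a nondegenerate refinement of dimension at most
$1+d^2\ln(n+1)$.

The construction draws on earlier ideas. Its basic step is the reflection
construction of M.~W.~Davis~\cite{Davis} with an abelian group, which is dual
to the power complexes of L.~Danzer~\cite{Danzer}. D.~Osajda~\cite{Osajda}
iterated reflections to raise dimension while preserving a local condition.
Building an acyclic space first and killing its fundamental group afterwards
follows D.~M.~Kan and W.~P.~Thurston~\cite{KT} and Quillen's plus construction.

Section~\ref{s:setup} contains the definitions, and Section~\ref{s:matchings}
turns refinements into matchings. The set systems are built in
Section~\ref{s:reflect}. They are applied to LP-type problems in
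Section~\ref{s:main} and to spherical dimension in Section~\ref{s:spheres}.
Section~\ref{s:margin} treats replicability and margins.

\section{Setup}\label{s:setup}

\subsection{Set systems and their complexes}

A {\bf set system} $K=(V,\cC)$ consists of a countable set $V$ of points and a
family $\cC$ of subsets, called {\bf blocks}, that covers $V$. The finite
subsets of the blocks form a simplicial complex $\Lambda(K)$. The blocks with
two elements are the edges of a graph $\Gamma(K)$ on $V$.

A {\bf triangle} of $K$ consists of points $v_1,v_2,v_3$ and blocks
$C_1,C_2,C_3$ with
\[
v_i\in C_j\iff i\ne j.
\]

\begin{definition}\label{d:admissible}
A set system $K$ is {\bf admissible} if
\begin{enumerate}
\item it has no triangle;
\item the empty set, the singletons and the intersection of any two blocks are
blocks;
\item $\Gamma(K)$ is connected, and so is its induced subgraph on each
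nonempty block.
\end{enumerate}
An {\bf antipode} of a set system is an involution $\iota$ of its points that
sends blocks to blocks and satisfies $C\cap\iota C=\varnothing$ for every
block $C$.
\end{definition}

\begin{example}\label{e:running}
Our running example is the square $K_1$. Its points are the elements of
$\ZZ/4$, and its blocks are the empty set, the singletons and the four edges
$\{v,v+1\}$. It is admissible, $\Lambda(K_1)$ is a circle, and $v\mapsto v+2$
is an antipode.
\end{example}

\subsection{LP-type problems}

An {\bf LP-type problem} $(V,w)$ consists of a finite set $V$ of constraints
and a map $w$ from $2^V$ to a totally ordered set. For all
$\sigma\subseteq\tau\subseteq V$ and $v\in V$ one requires:
\begin{itemize}
\item (monotonicity) $w(\sigma)\le w(\tau)$;
\item (locality) if $w(\sigma)=w(\tau)=w(\sigma\cup\{v\})$, then
$w(\tau\cup\{v\})=w(\tau)$.
\end{itemize}
A {\bf basis} is a set all of whose proper subsets have smaller value. Every
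set contains a basis of the same value. The {\bf dimension} is the largest
size of a basis, and the problem is {\bf nondegenerate} if distinct bases have
distinct values. A {\bf refinement} is an LP-type problem $(V,w')$ such that
$w(\sigma)<w(\tau)$ implies $w'(\sigma)<w'(\tau)$.

Put $\cl(\sigma)=\{v\mid w(\sigma\cup\{v\})=w(\sigma)\}$, and call the sets of
this form {\bf closed}.

\begin{lemma}\label{l:closure}
Let $\sigma\subseteq\tau$. Then $w(\sigma)=w(\tau)$ if and only if
$\tau\subseteq\cl(\sigma)$, and in this case $\cl(\sigma)=\cl(\tau)$.
\end{lemma}

\begin{proof}
If $\tau\subseteq\cl(\sigma)$, add the elements of $\tau$ to $\sigma$ one at a
time. By locality the value never changes. Conversely, suppose
$w(\sigma)=w(\tau)$. Locality gives $\cl(\sigma)\subseteq\cl(\tau)$, and
monotonicity gives the reverse inclusion. In particular
$\tau\subseteq\cl(\sigma)$.
\end{proof}

\subsection{The LP-type problem of a monomial ideal}

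Let $S$ be a polynomial ring over a field $\kk$, with a fixed monomial order.
Let $I$ be a proper monomial ideal with minimal generators $m_v$, $v\in V$.
The {\bf Taylor complex} of $I$ is the simplex $2^V$, with the face $\sigma$
labeled by $\lcm(\sigma)=\lcm(m_v\mid v\in\sigma)$. It supports a free
resolution of $I$.

The labeling is monotone. It is also local, since $\lcm(\sigma\cup\{v\})$
depends only on $\lcm(\sigma)$ and $v$. We call $(V,\lcm)$ the {\bf lcm
problem} of $I$.

\subsection{VC dimension and spherical dimension}

A family of sets {\bf shatters} a set $T$ if each subset of $T$ is the
intersection of $T$ with a member of the family. The {\bf VC dimension} is the
supremum of the sizes of the finite shattered sets. A {\bf concept class}
$\cH$ is a set of functions $X\to\{\pm1\}$, and its VC dimension is that of
the sets $h^{-1}(1)$, $h\in\cH$.

Let $X$ be finite. The {\bf error} of $h\colon X\to\{\pm1\}$ under a
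probability distribution $\mu$ on $X\times\{\pm1\}$ is
$\mu\{(v,y)\mid h(v)\ne y\}$. We call $\mu$ {\bf realizable} if some
$h\in\cH$ has error zero, and we write $\bar\mu$ for $\mu$ with the two labels
exchanged. The {\bf spherical dimension}~\cite{CMW} of $\cH$ is the largest
$n$ for which there is a continuous family $\mu_x$, $x\in\Sph^n$, of
realizable distributions with $\mu_{-x}=\bar\mu_x$.

\section{Acyclic matchings from refinements}\label{s:matchings}

Let $V$ be finite and $Y\subseteq2^V$. A {\bf matching} on $Y$ is a set of
disjoint pairs $\{\sigma,\sigma\cup\{v\}\}\subseteq Y$ with $v\notin\sigma$.
Direct each inclusion $\sigma\subset\sigma\cup\{v\}$ in $Y$ upward if it is a
matched pair and downward otherwise. The matching is {\bf acyclic} if no
directed cycle results. Unmatched sets are {\bf critical}. A matching on a
Taylor complex is {\bf homogeneous} if matched faces have equal labels.

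We use the same three tools as the proof of \cite[Theorem~5.3]{Cooper}.

\begin{lemma}[{\cite[Lemma~3.3]{Cooper}}]\label{l:toggle}
For a fixed $v\in V$, the pairs $\{\sigma,\sigma\cup\{v\}\}\subseteq Y$ with
$v\notin\sigma$ form an acyclic matching on $Y$.
\end{lemma}

\begin{lemma}[{\bf Cluster Lemma} {\cite[Lemma~4.2]{Jonsson}}]\label{l:cluster}
Given an order-preserving map from $Y$ to a poset and an acyclic matching on
each of its fibers, the union of these matchings is acyclic.
\end{lemma}

\begin{theorem}[{\cite[Proposition~1.2, Theorem~1.3]{BW}}]\label{t:BW}
A homogeneous acyclic matching on the Taylor complex of $I$ yields a free
resolution of $I$ whose $i$th module has a basis indexed by the critical sets
of size $i+1$.
\end{theorem}

The classes to which we apply these tools are the intervals
$[B,T]=\{\sigma\mid B\subseteq\sigma\subseteq T\}$. Their connection with
nondegeneracy is also the basis of \cite{MS}.

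\begin{lemma}\label{l:intervals}
A monotone map $w$ on $2^V$ is a nondegenerate LP-type problem if and only if
each of its nonempty fibers is an interval. In that case the bases are the
least elements of the fibers.
\end{lemma}

\begin{proof}
In a nondegenerate problem a nonempty fiber contains exactly one basis $B$,
and every set in the fiber contains $B$. By Lemma~\ref{l:closure} the fiber is
$[B,\cl(B)]$. Conversely, suppose the fibers are intervals. An interval that
contains $\tau$ and $\sigma\cup\{v\}$ contains $\tau\cup\{v\}$, which gives
locality. The bases are the minimal elements of the fibers, and each fiber has
just one.
\end{proof}

\begin{theorem}[{\bf Refinements bound projective dimension}]\label{t:bound}
If the lcm problem of $I$ has a nondegenerate refinement of dimension $D$,
then $\pd_S(I)\le D-1$.
\end{theorem}

\begin{proof}
Let $w'$ be the refinement. Its fibers are intervals $[B,T]$ with $|B|\le D$.
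If $T\ne B$, choose $v\in T\ssm B$. Then Lemma~\ref{l:toggle} gives an acyclic
matching on $[B,T]$ with no critical set. Since $w'$ is monotone,
Lemma~\ref{l:cluster} shows that the union of these matchings is acyclic. It
is homogeneous, because sets with the same value of $w'$ have the same lcm.
Its critical sets come from the fibers with $T=B$, so they have at most $D$
elements. Now apply Theorem~\ref{t:BW}.
\end{proof}

This is a multigraded counterpart of the topological obstruction in
\cite{M09}.

\begin{example}\label{e:ideal}
Let $I=(ab,bc,cd,da)$. Its lcm problem has dimension two, and the bases
$\{ab,cd\}$ and $\{bc,da\}$ have the same value. Since $\pd_S(I)=2$, every
nondegenerate refinement has dimension at least three. The faces whose label
is not $abcd$ form the circle $\Lambda(K_1)$ of Example~\ref{e:running}.
\end{example}

\section{Reflections of admissible set systems}\label{s:reflect}

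The aim of this section is to raise the dimension of the circle in
Example~\ref{e:ideal} without creating a triangle.

\begin{construction}[{\bf Reflecting in every block}]\label{c:reflect}
Let $K=(V,\cC)$ be admissible.
\begin{enumerate}
\item Let $G$ be the group of finite sets of nonempty blocks under symmetric
difference, which we write as $+$.
\item In $G\times V$, identify $(g,v)$ with $(h,v)$ whenever $v$ lies in every
member of $g+h$. This is an equivalence relation, because
$g+k\subseteq(g+h)\cup(h+k)$.
\item Write $gv$ for the class of $(g,v)$, and put $gZ=\{gv\mid v\in Z\}$ for
$Z\subseteq V$. The sets $gV$ are copies of $V$, called {\bf chambers}. We
identify $V$ with the chamber of $g=\varnothing$.
\item Let $W(K)$ be the set system on these classes whose blocks are the sets
$gC$ with $g\in G$, $C\in\cC$, and the chambers $gV$ with $g\ne\varnothing$.
Let $U(K)$ be $W(K)$ with the block $V$ added.
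\end{enumerate}
For $Z,Z'\subseteq V$ the definition gives
\begin{equation}\label{e:meet}
gZ\cap hZ'=gZ''=hZ'',\qquad\text{where }
Z''=Z\cap Z'\cap\bigcap_{C\in g+h}C.
\end{equation}
\end{construction}

\begin{proposition}[{\bf Reflection preserves admissibility}]\label{p:adm}
The systems $W(K)$ and $U(K)$ are admissible, and they are finite if $K$ is.
Every block of $K$ is a block of $W(K)$, and every block of $W(K)$ meets $V$
in a block of $K$.
\end{proposition}

\begin{proof}
Finiteness is clear. For $Z,Z'\in\cC\cup\{V\}$, the set $Z''$ in
\eqref{e:meet} belongs to $\cC$, except possibly when $Z=Z'=V$ and $g=h$. This
gives the last sentence of the statement and condition~(2) of
Definition~\ref{d:admissible}.

The map $v\mapsto gv$ sends edges to edges, so every chamber and every
nonempty block induces a connected graph. For a nonempty block $C$ we have
\begin{equation}\label{e:mirror}
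gC=gV\cap(g+\{C\})V.
\end{equation}
So these two chambers meet. The elements $\{C\}$ generate $G$, and
condition~(3) follows.

It remains to exclude a triangle in $U(K)$. Suppose there is one, with points
$p_1,p_2,p_3$. By \eqref{e:mirror} its $i$th block is an intersection of
chambers, one of which misses $p_i$. We may therefore assume that the three
blocks are chambers $g_1V,g_2V,g_3V$. For each $i$, with
$\{i,j,k\}=\{1,2,3\}$, there is then a point $v_i\in V$ such that
\[
p_i=g_jv_i=g_kv_i\ne g_iv_i.
\]
Thus $v_i$ lies in every member of $g_j+g_k$, while some $C_i\in g_i+g_j$
misses $v_i$. It follows that $C_i\notin g_j+g_k$, and hence that
$C_i\in g_i+g_k$. But $v_k$ lies in every member of $g_i+g_j$, and $v_j$ lies
in every member of $g_i+g_k$. So $C_i$ contains $v_j$ and $v_k$. The points
$v_i$ and the blocks $C_i$ form a triangle of $K$, a contradiction.
\end{proof}

\begin{proposition}[{\bf Reflection kills homology}]\label{p:kill}
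The inclusion $\Lambda(K)\subseteq\Lambda(W(K))$ induces the zero map on
reduced homology with any coefficients.
\end{proposition}

\begin{proof}
Let $z$ be a reduced cycle of $\Lambda(K)$ of nonnegative degree. Choose a
finite set $\cD$ of nonempty blocks such that each simplex of $z$ lies in a
member of $\cD$. If the oriented simplex $\sigma$ lies in $C\in\cD$, then
$g\sigma=(g+\{C\})\sigma$ for all $g$. Pair the subsets of $\cD$ by adding or
deleting $C$, as in Lemma~\ref{l:toggle}. Paired terms cancel, so
$\sum_{g\subseteq\cD}(-1)^{|g|}g\sigma=0$. Summing over the simplices of $z$
gives
\begin{equation}\label{e:alternate}
z=-\sum_{\varnothing\ne g\subseteq\cD}(-1)^{|g|}\,gz.
\end{equation}
Each $gz$ on the right is a reduced cycle in the full simplex on the block
$gV$. It is therefore a boundary in $\Lambda(W(K))$.
\end{proof}

\begin{example}
For the square $K_1$, let $\cD$ consist of the four edges. The sixteen
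chambers $gV$ with $g\subseteq\cD$, drawn as squares, form a $4\times4$ grid
on a torus. Equation~\eqref{e:alternate} says that the boundary of one square
also bounds the other fifteen.
\end{example}

\begin{corollary}\label{c:homology}
Starting from the square, put $K_{j+1}=U(K_j)$. Then $K_j$ is finite and
admissible, and $\widetilde H_j(\Lambda(K_j);\kk)\ne0$ for every $j\ge1$.
\end{corollary}

\begin{proof}
The complex $\Lambda(K_{j+1})$ is the union of $\Lambda(W(K_j))$ and the
simplex on the points of $K_j$. By Proposition~\ref{p:adm} these two meet in
$\Lambda(K_j)$. By Proposition~\ref{p:kill} the Mayer--Vietoris map
$\widetilde H_{j+1}(\Lambda(K_{j+1});\kk)\to\widetilde H_j(\Lambda(K_j);\kk)$
is surjective, and the claim follows by induction.
\end{proof}

\section{Degeneracy cannot be removed in bounded dimension}\label{s:main}

We now combine the two preceding sections.

\begin{theorem}[{\bf Main Theorem}]\label{t:main}
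Let $j\ge1$ and write $K_j=(V,\cC)$. In $S=\kk[x_C\mid C\in\cC]$, let $I$ be
generated by the monomials
\[
m_v=\prod_{C\in\cC,\ v\notin C}x_C\qquad(v\in V).
\]
Then:
\begin{enumerate}
\item the lcm problem of $I$ has dimension at most two;
\item $\pd_S(I)\ge j+1$;
\item every nondegenerate refinement of the lcm problem has dimension at least
$j+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The generators are minimal, since $x_{\{v\}}$ divides all of them except
$m_v$. For $\sigma\subseteq V$ we have
\begin{equation}\label{e:label}
x_C\nmid\lcm(\sigma)\iff\sigma\subseteq C.
\end{equation}

\noindent{\bf Step 1.} We bound the size of a basis. Suppose a basis $B$
contains three distinct points $v_1,v_2,v_3$. Deleting $v_i$ changes the lcm.
By \eqref{e:label}, some block $C_i$ contains $B\ssm\{v_i\}$ and misses $v_i$.
This is a triangle of $K_j$, which is impossible. Hence (1) holds.

\medskip
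\noindent{\bf Step 2.} We find a nonzero Betti number. Let $m$ be the product
of all the variables. By \eqref{e:label}, the faces labeled $m$ are exactly
the sets not in $\Lambda(K_j)$. After tensoring the Taylor resolution with
$\kk$, its part of multidegree $m$ is therefore the chain complex of the pair
$(2^V,\Lambda(K_j))$. Corollary~\ref{c:homology} gives
\[
\Tor^S_{j+1}(I,\kk)_m\cong H_{j+1}(2^V,\Lambda(K_j);\kk)
\cong\widetilde H_j(\Lambda(K_j);\kk)\ne0,
\]
which proves (2).

\medskip
\noindent{\bf Conclusion.} Part (3) follows from (2) and
Theorem~\ref{t:bound}.
\end{proof}

\begin{remark}\label{r:one}
Nothing similar happens in dimension one. There the value of a nonempty set is
the largest value of its singletons. Order $V$ by these values, breaking ties
arbitrarily. Send each nonempty set to its largest element and the empty set
to a new least value. The result is a nondegenerate refinement of dimension
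one.
\end{remark}

The loss in Theorem~\ref{t:main} can only grow slowly with the number of
constraints. The proof uses a greedy decision tree in the manner of
A.~Ehrenfeucht and D.~Haussler~\cite{EH}.

\begin{theorem}[{\bf A logarithmic upper bound}]\label{t:upper}
An LP-type problem $(V,w)$ of dimension $d\ge1$ with $|V|=n$ has a
nondegenerate refinement of dimension at most $1+d^2\ln(n+1)$.
\end{theorem}

\begin{proof}
Each closed set is the closure of a basis, so there are at most $N=(n+1)^d$
closed sets. Fix total orders on them and on $V$. Let $T$ be closed. By
Lemma~\ref{l:closure}, the sets with closure $T$ are the subsets of $T$ of
value $w(T)$. Equivalently, they are the subsets of $T$ that lie in no closed
set of value less than $w(T)$.

\medskip
\noindent{\bf Step 1.} We attach a string of answers to each $\sigma$ with
closure $T$. We maintain sets $B\subseteq\sigma\subseteq R$, starting from
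$B=\varnothing$ and $R=T$. Let $\cQ$ be the family of closed sets that contain
$B$ and have value less than $w(T)$. While $\cQ\ne\varnothing$, take the first
$v\in R\ssm B$ that lies in the fewest members of $\cQ$, and ask whether
$v\in\sigma$. If so, add $v$ to $B$. If not, delete $v$ from $R$.

The set $R$ always contains a basis of value $w(T)$. Each member of $\cQ$
misses one of the at most $d$ elements of this basis, and that element is not
in $B$. So $v$ exists, and at least $|\cQ|/d$ members of $\cQ$ miss it. If
there are $s\ge1$ positive answers in all, then just before the last one we
have $1\le|\cQ|\le Ne^{-(s-1)/d}$. The final set $B$ thus has at most
$1+d\ln N$ elements.

\medskip
\noindent{\bf Step 2.} We define the refinement. Let $w'(\sigma)$ be the
triple formed by $w(\sigma)$, $\cl(\sigma)$ and the string of answers. Order
strings and triples lexicographically, with ``no'' before ``yes''. Then
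$w(\sigma)<w(\tau)$ implies $w'(\sigma)<w'(\tau)$.

If $\sigma\subseteq\tau$ and $w(\sigma)=w(\tau)$, then the closures agree. The
first answer that differs, if there is one, is ``no'' for $\sigma$ and ``yes''
for $\tau$. So $w'$ is monotone.

When the procedure stops, $\cQ$ is empty. Every set in the final interval
$[B,R]$ then has closure $T$ and produces the same answers, so this interval is
the fiber of $w'$ through $\sigma$. Lemma~\ref{l:intervals} completes the
proof.
\end{proof}

Each step from $K_j$ to $K_{j+1}$ increases the size exponentially, so our
examples are far from this bound. We do not determine the true rate of growth.

\section{Spheres of every dimension occur in VC dimension two}\label{s:spheres}

A shattered set of three points gives a triangle, so admissible systems have
VC dimension at most two. To pass from their homology to maps of spheres, we
need the basic theorem of equivariant obstruction theory.

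\begin{theorem}[{\cite[Section~II.3]{tD}}]\label{t:obstruction}
Let $(P,P_0)$ be a pair of CW complexes on which $\ZZ/2$ acts by freely
permuting the cells, and let $Z$ be a simply connected $\ZZ/2$-space. Suppose
that
\[
H^{i+1}\big(\Hom_{\ZZ[\ZZ/2]}(C_*(P,P_0),\pi_i(Z))\big)=0
\qquad\text{for all } i\ge2.
\]
Then, for each $n$, every equivariant map $P_0\to Z$ extends equivariantly
over the $n$-skeleton of $P$.
\end{theorem}

\begin{proposition}\label{p:spheres}
There is a set system $Y$ of VC dimension at most two, with an antipode
$\iota$, such that for every $n$ there is a continuous map
$f\colon\Sph^n\to\Lambda(Y)$ with $f(-x)=\iota f(x)$.
\end{proposition}

\begin{proof}
We build an acyclic system with an antipode, make it simply connected without
raising the VC dimension, and then apply Theorem~\ref{t:obstruction}.

\medskip
\noindent{\bf Step 1.} We make Construction~\ref{c:reflect} symmetric. Let
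$K=(V,\cC)$ be admissible with antipode $\iota$. Let $K'$ be the union of two
copies $W^+$ and $W^-$ of $W(K)$, glued along $V$. Its blocks are those of the
two copies. Extend $\iota$ by sending $gv$ in $W^\pm$ to $(\iota g)(\iota v)$
in $W^\mp$, where $\iota g=\{\iota C\mid C\in g\}$.

By Proposition~\ref{p:adm}, every block of $K'$ meets $V$ in a block of $K$.
Blocks from different copies therefore meet in a block of $K$, and
conditions~(2) and~(3) of Definition~\ref{d:admissible} hold for $K'$.

In a triangle of $K'$, two of the blocks belong to the same copy, say $W^+$.
These two blocks together contain all three points. If the third block belongs
to $W^-$, replace it by its intersection with $V$. This gives a triangle of
$W^+$, which is impossible. So $K'$ is admissible.

Finally, a block $C$ and its image $\iota C$ lie in opposite copies, so
\[
C\cap\iota C=(C\cap V)\cap\iota(C\cap V)=\varnothing.
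\]
Thus $\iota$ is an antipode of $K'$.

\medskip
\noindent{\bf Step 2.} We pass to the limit. Let $K_\infty$ be the union of
the chain $K_1\subseteq K_1'\subseteq K_1''\subseteq\cdots$ that starts with
the square. A triangle would appear at a finite stage, and the other
conditions also pass to the union. So $K_\infty$ is admissible and has an
antipode. Every cycle lies in a finite stage and, by Proposition~\ref{p:kill},
bounds in the next. Hence
\begin{equation}\label{e:acyclic}
\widetilde H_*(\Lambda(K_\infty);\ZZ)=0.
\end{equation}
From now on $V$ is the set of points of $K_\infty$, and
$\Gamma=\Gamma(K_\infty)$.

\medskip
\noindent{\bf Step 3.} We define $Y$ and bound its VC dimension. Add two
disjoint copies $V^\pm=\{v^\pm\mid v\in V\}$ of $V$. The blocks of $Y$ are the
blocks of $K_\infty$, the sets $V^+$ and $V^-$, and the squares
\[
Q^\pm_{uv}=\{u,v,u^\pm,v^\pm\}\qquad\text{for the edges $\{u,v\}$ of }\Gamma.
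\]
The rule $\iota(v^\pm)=(\iota v)^\mp$ extends $\iota$ to an antipode of $Y$.

Suppose that a set $T$ of three points is shattered. It lies in a block, so
one of the following holds.
\begin{itemize}
\item $T\subseteq V$. Every block of $Y$ meets $V$ in a block of $K_\infty$.
The blocks that cut out the three pairs in $T$ thus give a triangle of
$K_\infty$.
\item $T\subseteq V^\pm$. Only squares can cut out a pair in $T$. So the three
pairs are copies of edges of $\Gamma$, and these edges form a triangle of
$K_\infty$.
\item $T\subseteq Q^\pm_{uv}$. Then $T$ contains $\{u,v^\pm\}$ or
$\{v,u^\pm\}$. No other block contains that pair, so it cannot be cut out of
$T$.
\end{itemize}
Each case is impossible, so $Y$ has VC dimension at most two.

\medskip
\noindent{\bf Step 4.} We show that $\Lambda(Y)$ is simply connected. Two
points of a block of $K_\infty$ are joined by a path of $\Gamma$ inside that
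block, and the block spans a simplex. Hence
$\pi_1(\Gamma)\to\pi_1(\Lambda(K_\infty))$ is surjective.

Let $L^\pm$ be the subcomplex spanned by $V^\pm$ and the squares $Q^\pm_{uv}$.
Let $\rho$ be the simplicial self-map of $L^\pm$ that sends both $v$ and
$v^\pm$ to $v^\pm$. For each face $\sigma$ the set $\sigma\cup\rho(\sigma)$ is
a face, so $\rho$ is homotopic to the identity. Its image is the simplex on
$V^\pm$, so $L^\pm$ is contractible.

Now $\Lambda(Y)$ is obtained from $\Lambda(K_\infty)$ by attaching $L^+$ and
then $L^-$, each along the connected graph $\Gamma$. By van Kampen's theorem
the first attachment kills the fundamental group and the second leaves it
trivial.

\medskip
\noindent{\bf Conclusion.} Triangulate $\Sph^n$ as the boundary of a
cross-polytope. Put $P_0=\Lambda(K_\infty)$, and let $P=P_0*\Sph^n$ be the
join, with the diagonal involution. No nonempty simplex of $P$ is invariant.
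By \eqref{e:acyclic} the complex $P_0$ is acyclic, and hence so is the join
$P$.

Therefore $C_*(P,P_0)$ is an exact complex of free $\ZZ[\ZZ/2]$-modules that
is bounded below. It is split exact, so the groups in
Theorem~\ref{t:obstruction} vanish. By Step~4 that theorem applies to the
inclusion $P_0\to\Lambda(Y)$. Restricting the extension to $\Sph^n$ gives $f$.
\end{proof}

\begin{remark}\label{r:coordinates}
By compactness, the image of $f$ involves only a finite $\iota$-invariant set
$X$ of points. The barycentric coordinates $f_v\colon\Sph^n\to[0,1]$,
$v\in X$, are continuous, have sum $1$, and satisfy $f_v(-x)=f_{\iota v}(x)$.
For each $x$, the set $\{v\mid f_v(x)>0\}$ lies in some block $C_x$ of $Y$.
\end{remark}

\begin{theorem}[{\bf Spherical dimension is unbounded}]\label{t:spheres}
For every $n$ there is a concept class $\cH_n$ on a finite set that has VC
dimension at most two and spherical dimension at least $n$.
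\end{theorem}

\begin{proof}
Keep the notation of Remark~\ref{r:coordinates}. For a block $C$ of $Y$, let
$h_C\colon X\to\{\pm1\}$ be $1$ exactly on $C\cap X$. These functions form a
class $\cH_n$ of VC dimension at most two. Define
\[
\mu_x(v,1)=\tfrac12f_v(x),\qquad \mu_x(v,-1)=\tfrac12f_v(-x).
\]
This family is continuous, and $\mu_{-x}=\bar\mu_x$. The points that $\mu_x$
labels $1$ lie in $C_x$. Those that it labels $-1$ lie in $\iota C_x$, which
is disjoint from $C_x$. So $h_{C_x}$ has error zero under $\mu_x$.
\end{proof}

\section{Replicability and half-spaces with margin}\label{s:margin}

The {\bf list replicability number}~\cite{CMY} of a class on a finite set $X$
is the least $L$ with the following property. For all $\eta,\delta>0$ there is
a randomized rule that turns a fixed number of independent samples into a
function $X\to\{\pm1\}$, such that each realizable $\mu$ has a list of at most
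$L$ functions, all of error at most $\eta$, which contains the output with
probability at least $1-\delta$.

The passage from spheres to lists is due to Chase, Chornomaz, Moran and
Yehudayoff~\cite{CCMY}. We include the short argument.

\begin{corollary}[{\bf List replicability is unbounded}]\label{c:list}
The list replicability number $L$ of $\cH_n$ is greater than $n/2$.
\end{corollary}

\begin{proof}
Fix a rule for $\eta=1/3$ and $\delta=1/(L+2)$. For $h\colon X\to\{\pm1\}$,
let $O_h$ be the set of $x\in\Sph^n$ such that, under $\mu_x$, the error of
$h$ is less than $1/2$ and the rule outputs $h$ with probability greater than
$\delta$. These sets are open. They cover $\Sph^n$, since
$(1-\delta)/L>\delta$. If $x\in O_h$, then $h$ is on the list of $\mu_x$, so
no point lies in more than $L$ of the sets. No $O_h$ contains both $x$ and
$-x$, because the two errors have sum $1$.

Let $(\phi_h)$ be a partition of unity subordinate to this cover. Then
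$x\mapsto\frac12(\phi_h(x)-\phi_h(-x))_h$ is an odd map to the
$(2L-1)$-skeleton of the boundary of a cross-polytope. A free $\ZZ/2$-complex
of dimension at most $2L-1$ maps equivariantly to $\Sph^{2L-1}$. The
Borsuk--Ulam theorem now gives $n\le2L-1$.
\end{proof}

Let $0<\gamma<1$. A {\bf disambiguation} of the half-spaces with margin
$\gamma$ is a family of subsets of $\Sph^n$ such that, for each $u\in\Sph^n$,
some member contains the cap $\{x\mid\langle x,u\rangle\ge\gamma\}$ and misses
the opposite cap. Recall that $\vc(n,\gamma)$ is the least VC dimension of
such a family. The link between disambiguations and spherical dimension was
found in \cite{CMW}.

\begin{corollary}[{\bf Margins that depend on the dimension}]\label{c:caps}
For every $n$ there is $\gamma_n<1$ such that $\vc(n,\gamma)\le2$ whenever
$\gamma_n\le\gamma<1$.
\end{corollary}

\begin{proof}
Use the notation of Remark~\ref{r:coordinates}. For $x\in\Sph^n$, let
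$\varphi(x)$ be a point $v\in X$ that maximizes $f_v(x)$, with the choices
made so that $\varphi(-x)=\iota\varphi(x)$. The sets $\varphi^{-1}(C)$, for
the blocks $C$ of $Y$, form a family of VC dimension at most two.

By uniform continuity there is $0<\gamma_n<1$ such that
$|f_v(x)-f_v(u)|<1/|X|$ for all $v$ whenever $\langle x,u\rangle\ge\gamma_n$.
For such $x$ and $u$, the inequality $f_{\varphi(x)}(x)\ge1/|X|$ gives
$f_{\varphi(x)}(u)>0$. Hence $\varphi(x)\in C_u$ and
$\varphi(-x)\in\iota C_u$. So $\varphi^{-1}(C_u)$ contains the cap around $u$
and misses the opposite cap.
\end{proof}

Our last result shows that $\gamma_n$ must tend to $1$. Its proof is
independent of the preceding sections. It uses Ramsey's theorem to make an
arbitrary completion depend only on order patterns, a device also used in
communication complexity~\cite{FHHH}.

\begin{theorem}[{\bf Fixed margins}]\label{t:fixed}
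For every $0<\gamma<1$ and every $k\ge1$, we have $\vc(n,\gamma)>k$ for all
sufficiently large $n$.
\end{theorem}

\begin{proof}
Choose an integer $q$ with $(1-\gamma)q\ge k+1$, and fix a disambiguation on
$\Sph^n$. For $A=\{a_1<\dots<a_q\}\subseteq\{1,\dots,n+1\}$, put
\[
x_A=\frac1{\sqrt q}\sum_{i=1}^q(-1)^i\,\mathbf e_{a_i}\in\Sph^n.
\]
For each such set $B=\{b_1<\dots<b_q\}$, choose a member $H_B$ of the
disambiguation that serves for $u=x_B$. Let $\chi(A,B)$ be $1$ if $x_A\in H_B$
and $-1$ otherwise.

\medskip
\noindent{\bf Step 1.} We make $\chi$ depend only on order. The {\bf type} of
$(A,B)$ records, for all $i$ and $j$, whether $a_i<b_j$, $a_i=b_j$ or
$a_i>b_j$. A pair of a given type is determined by $A\cup B$, and the type
fixes the size of this union. So for each type, $\chi$ is a two-coloring of the
subsets of one size. Apply Ramsey's theorem once for each of the finitely many
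types. If $n$ is large in terms of $q$, we obtain $4q+2$ coordinates on which
$\chi(A,B)$ depends only on the type. Rename them $1,\dots,4q+2$ in increasing
order.

\medskip
\noindent{\bf Step 2.} We choose the pairs. Start from $a_i=4i$ and
$b_i=4i+2$, and let $s$ be the value of $\chi$ on this pair. Put
$E=\{1,\dots,q-1\}$. For $P,Q\subseteq E$, define $A_P$ and $B_Q$ as follows.
\begin{itemize}
\item If $s=-1$, move $a_i$ to $4i+1$ for $i\in P$, and move $b_i$ to $4i+1$
for $i\in Q$.
\item If $s=1$, move $a_{i+1}$ to $4i+3$ for $i\in P$, and move $b_i$ to
$4i+3$ for $i\in Q$.
\end{itemize}
In both cases $a_1\le b_1\le a_2\le\dots\le b_q$. The only equalities are
$a_i=b_i$ in the first case and $b_i=a_{i+1}$ in the second, and they occur
exactly for $i\in P\cap Q$. So the type of $(A_P,B_Q)$ depends only on
$P\cap Q$. Hence there is a function $F$ on the subsets of $E$ such that
\[
\chi(A_P,B_Q)=F(P\cap Q),\qquad\text{while}\qquad
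\langle x_{A_P},x_{B_Q}\rangle=-s\,\frac{|P\cap Q|}{q}.
\]

\noindent{\bf Conclusion.} We have $F(\varnothing)=s$, and the margin
condition gives $F(J)=-s$ whenever $|J|\ge\gamma q$. Choose $J\subseteq E$
maximal with $F(J)=s$. Then $|E\ssm J|>q-1-\gamma q\ge k$. For $i\in E\ssm J$
and $Q\subseteq E\ssm J$, maximality gives
\[
\chi(A_{J\cup\{i\}},B_{J\cup Q})=
\begin{cases}
F(J\cup\{i\})=-s&\text{if } i\in Q,\\
F(J)=s&\text{if } i\notin Q.
\end{cases}
\]
The sets $H_{B_{J\cup Q}}$ therefore shatter the more than $k$ points
$x_{A_{J\cup\{i\}}}$, $i\in E\ssm J$.
\end{proof}

This proof uses only finitely many points of $\Sph^n$. It therefore applies
also when a disambiguation is only required to agree with each half-space on
every finite set of points outside the margin.

\begin{thebibliography}{99}

\bibitem{AHHM} N.~Alon, S.~Hanneke, R.~Holzman and S.~Moran, \emph{A theory of
PAC learnability of partial concept classes}, Proceedings of FOCS 2021.

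\bibitem{BW} E.~Batzies and V.~Welker, \emph{Discrete Morse theory for
cellular resolutions}, J. Reine Angew. Math. \textbf{543} (2002), 147--168.

\bibitem{BHHLT} A.~Blondal, H.~Hatami, P.~Hatami, C.~Lalov and S.~Tretiak,
\emph{Borsuk--Ulam and replicable learning of large-margin halfspaces},
preprint, 2025.

\bibitem{CCMY} Z.~Chase, B.~Chornomaz, S.~Moran and A.~Yehudayoff, \emph{Local
Borsuk--Ulam, stability, and replicability}, Proceedings of STOC 2024.

\bibitem{CMY} Z.~Chase, S.~Moran and A.~Yehudayoff, \emph{Stability and
replicability in learning}, Proceedings of FOCS 2023.

\bibitem{CMW} B.~Chornomaz, S.~Moran and T.~Waknine, \emph{Spherical
dimension}, Proceedings of COLT 2025.

\bibitem{Cooper} S.~M.~Cooper, S.~El Khoury, S.~Faridi, S.~Mayes-Tang,
S.~Morey, L.~M.~\c{S}ega and S.~Spiroff, \emph{Morse resolutions of powers of
square-free monomial ideals of projective dimension one}, J. Algebraic Combin.
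\textbf{55} (2022), 1085--1122.

\bibitem{Danzer} L.~Danzer, \emph{Regular incidence-complexes and
dimensionally unbounded sequences of such, I}, Ann. Discrete Math. \textbf{20}
(1984), 115--127.

\bibitem{Davis} M.~W.~Davis, \emph{Groups generated by reflections and
aspherical manifolds not covered by Euclidean space}, Ann. of Math.
\textbf{117} (1983), 293--324.

\bibitem{tD} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, Berlin,
1987.

\bibitem{EH} A.~Ehrenfeucht and D.~Haussler, \emph{Learning decision trees
from random examples}, Inform. and Comput. \textbf{82} (1989), 231--246.

\bibitem{FHHH} Y.~Fang, L.~Hambardzumyan, N.~Harms and P.~Hatami, \emph{No
complete problem for constant-cost randomized communication}, Proceedings of
STOC 2024.

\bibitem{HHM} H.~Hatami, K.~Hosseini and X.~Meng, \emph{A Borsuk--Ulam lower
bound for sign-rank and its applications}, Proceedings of STOC 2023.

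\bibitem{Jonsson} J.~Jonsson, \emph{Simplicial complexes of graphs}, Lecture
Notes in Math., vol.~1928, Springer, Berlin, 2008.

\bibitem{KT} D.~M.~Kan and W.~P.~Thurston, \emph{Every connected space has the
homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{M95} J.~Matou\v{s}ek, \emph{On geometric optimization with few
violated constraints}, Discrete Comput. Geom. \textbf{14} (1995), 365--384.

\bibitem{M09} J.~Matou\v{s}ek, \emph{Removing degeneracy in LP-type problems
revisited}, Discrete Comput. Geom. \textbf{42} (2009), 517--526.

\bibitem{MS} J.~Matou\v{s}ek and P.~\v{S}kovro\v{n}, \emph{Removing degeneracy
may require a large dimension increase}, Theory Comput. \textbf{3} (2007),
159--177.

\bibitem{Osajda} D.~Osajda, \emph{A construction of hyperbolic Coxeter
groups}, Comment. Math. Helv. \textbf{88} (2013), 353--367.

\bibitem{SW} M.~Sharir and E.~Welzl, \emph{A combinatorial bound for linear
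programming and related problems}, Proceedings of STACS 1992.

\end{thebibliography}

\end{document}
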